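\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
{\theoremstyle{definition}\newtheorem{Remark}[Theorem]{Remark}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hb}{\hbar}
\newcommand{\thb}{\tilde\hbar}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator*{\Res}{Res}
\allowdisplaybreaks

\title{Spectral Determinants of Quantum Mirror Curves\\ of General Toric Calabi--Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
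\maketitle

\begin{abstract}
The topological string/spectral theory conjecture of Grassi--Hatsuda--Mari\~no and Codesido--Grassi--Mari\~no expresses the Fredholm determinant of a quantum mirror curve through the topological vertex and the Nekrasov--Shatashvili free energy. This formula is proved for every smooth semi-projective toric Calabi--Yau threefold with a compact divisor, hence for mirror curves of any genus, and for almost every Planck constant $\hbar>0$. The Nekrasov--Shatashvili free energy is understood as the generating function of quantum periods. All series are shown to converge at large radius, and the formula holds there as an identity of analytic functions. The resolvent is first constructed for glued strip geometry from two discrete Riemann--Hilbert problems with parameters $\hbar$ and $4\pi^2/\hbar$. The first one yields the quantum curve, and the tau function of the second one is a sum of topological vertex partition functions. Flops and degenerations lead to the general case.
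\end{abstract}

\section{Introduction}

A toric Calabi--Yau threefold is encoded in a triangulated lattice polygon $\Delta$. The equation of its mirror curve becomes, upon imposing $[x,y]=i\hb$, the operator
\begin{gather}
L=\sum_{u\in\Delta\cap\ZZ^2}c_u\,e^{u_1x+u_2y},\label{L}
\end{gather}
which is called the quantum mirror curve \cite{ADKMV}. Takasaki and Nakatsu \cite{TN} derive such operators from the topological vertex \cite{AKMV} for strip geometry and the closed topological vertex. In their derivation the open string amplitudes form a KP tau function, and the curve is an equation for a $q$-difference Kac--Schwarz operator. Those threefolds contain no compact divisor.

When $\Delta$ has $g>0$ interior lattice points, the mirror curve has genus $g$, and $L$ is expected to be tied to the vertex in a different way. One can then form the Fredholm determinant $\Xi$ of $L$ on $L^2(\RR)$, an entire function of the $g$ interior coefficients. Grassi, Hatsuda and Mari\~no \cite{GHM} for $g=1$, and Codesido, Grassi and Mari\~no \cite{CGM} for all $g$, conjectured that
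\begin{gather}
\Xi=e^{A}\sum_{k\in\ZZ^g}e^{J(m+2\pi ik)}.\label{TSST}
\end{gather}
Here $m$ is the image of $(\log c_u)$ under the quantum mirror map, and $A$ does not depend on the interior coefficients. The grand potential $J$, which goes back to ABJM theory \cite{HMMO}, has three parts: a cubic polynomial, a transform of the Nekrasov--Shatashvili (NS) free energy at $q=e^{i\hb}$, and the topological vertex free energy at the dual parameter $\tilde q=e^{4\pi^2i/\hb}$. This is known as the topological string/spectral theory (TS/ST) correspondence.

The conjecture has passed many tests, see for instance \cite{GHM,CGM,CGuM}. The trace class property is established in \cite{KM,LST}. A four-dimensional limit is proved for the $SU(N)$ geometries \cite{BGT1,GGH}, and other consequences are derived in \cite{DKS,BGR}. Relations to $q$-Painlev\'e tau functions are studied in \cite{BGT2,Gav}, and an open string version in \cite{FG}. We know of no published proof of (\ref{TSST}) at generic $\hb$.

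In this paper we prove (\ref{TSST}) for every $\Delta$ and every regular unimodular triangulation, in the region where all K\"ahler parameters are large (Theorem \ref{main}). Convergence of all series is part of the result. Three qualifications should be stated at once.
\begin{itemize}\itemsep=0pt
\item[1.] We assume that $\hb/2\pi$ is Diophantine, that is, there are $c,N>0$ such that
\begin{gather}
|\hb k+2\pi k'|\ge c\,(|k|+|k'|)^{-N},\qquad (k,k')\in\ZZ^2\setminus\{0\}.\label{dioph}
\end{gather}
This holds for almost every $\hb>0$. It excludes rational $\hb/2\pi$, where individual terms of $J$ have poles.
\item[2.] The NS free energy is defined by the quantum periods of $L$, as in \cite{ACDKV}. Its identification with a limit of refined BPS invariants (see \cite{ACDKV,NPS}) is a separate statement, which we neither use nor prove.
\item[3.] We give no closed formula for the normalization $A$.
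\end{itemize}

The proof starts with a square $\Delta$, whose web is a stack of strip geometries. Each strip has a wave function made of quantum dilogarithms. We correct these functions by $2\pi i$-periodic factors so that their poles match along the glued legs, and the corrected functions solve an equation of the form (\ref{L}). An $i\hb$-periodic matrix then removes the poles, and the resolvent of $L$ can be written down. This matrix solves a discrete Riemann--Hilbert problem, and its tau function $\tau$ is a sum of vertex partition functions at $\tilde q$. The central identity is
\begin{gather*}
\frac{\partial\log\Xi}{\partial m_v}=\frac{\partial\log\tau}{\partial m_v}
+\frac1{2\pi i}\Big(\hb\frac{\partial}{\partial\hb}+\sum_um_u\frac{\partial}{\partial m_u}\Big)\log\frac{\lambda_{\rm right}}{\lambda_{\rm left}},
\end{gather*}
where the $\lambda$'s are the matching constants on the two vertical legs that bound the face $v$. The last term produces the remaining parts of $J$.

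Several ingredients have precedents. Cancellation of poles between a Baxter equation and its modular dual is used in \cite{KS,BKP,FG}, and minimal entire solutions go back to \cite{BF}. The shape of the resolvent is modelled on \cite{FT}. Discrete Riemann--Hilbert problems are due to \cite{Bor}, and expansions of tau functions into Nekrasov sums to \cite{GL,Gav}. Vertex sums with fluxes are known to be KP tau functions \cite{WYZ}. The residue computation in Lemma \ref{second} is akin to the symplectic form of \cite{KP}.

Section \ref{s2} defines both sides of (\ref{TSST}) and states the theorem. Sections \ref{s3}--\ref{s5} treat the square: they deal with the quantum curve, the dual tau function and the trace formula, in this order. Section \ref{s6} passes to all triangulations and all polygons.

\section{Spectral determinant and grand potential}\label{s2}

\subsection{Generalities}

Let $\Delta$ be a convex lattice polygon, $\cA=\Delta\cap\ZZ^2$, and $\cA^\circ\neq\varnothing$ the set of interior points. Let $\cK\subset\RR^\cA$ be the open convex cone of those $h$ for which every $(u,h_u)$ is a vertex of the lower convex hull. Finitely many walls divide $\cK$ into chambers. Each chamber induces a unimodular triangulation $\cT$, hence a smooth toric Calabi--Yau threefold. Curve classes lie in
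\begin{gather*}
\Lambda=\Big\{\beta\in\ZZ^\cA:\ \sum_u\beta_u=0,\ \sum_u\beta_uu=0\Big\}.
\end{gather*}
The class $\beta_e$ of an interior edge $e$ is supported on the two adjacent triangles and has the entry $1$ at the two vertices opposite to $e$. The chamber is $\{h:\beta_e\cdot h>0\text{ for all }e\}$. For $m\in\mathbb C^\cA$ we write
\begin{gather*}
t_\beta=-\beta\cdot m,\qquad t_e=t_{\beta_e},\qquad Q^\beta=e^{-t_\beta},\qquad \partial_v=\partial/\partial m_v .
\end{gather*}
A \emph{power series} is a series in the $Q^\beta$ with $\beta$ in the cone spanned by the $\beta_e$. A tilde on an additive variable means multiplication by $2\pi/\hb$, except that $\thb=4\pi^2/\hb$. We assume (\ref{dioph}) throughout. It holds for $\thb$ as well.

The operators $X^u=e^{u_1x+u_2y}$, $y=-i\hb\,d/dx$, act as
\begin{gather*}
X^{(j,l)}f(x)=e^{j(x-i\hb l/2)}f(x-i\hb l),\qquad X^uX^{u'}=q^{\det(u,u')/2}X^{u+u'}.
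\end{gather*}
They are positive and preserve the span $\cG$ of the functions $e^{-x^2/2\hb+bx}$, $b\in\mathbb C$. For positive $c_u$ and $v\in\cA^\circ$, let $L^{(v)}$ be the Friedrichs extension of $X^{-v/2}LX^{-v/2}=\sum c_uX^{u-v}$ from $\cG$. In the coherent state representation, $X^u$ is a Toeplitz operator whose symbol is a positive multiple of $e^{u_1x+u_2y}$. The form domain of $L^{(v)}$ is therefore the weighted Fock space $\bigcap_u\operatorname{Dom}X^{(u-v)/2}$, in which $\cG$ is dense. The reciprocal of the symbol is integrable, so $(L^{(v)})^{-1}$ is of trace class by Berezin's inequality, as in \cite{LST}.

The same holds for the boundary part $L_0=\sum_{u\notin\cA^\circ}c_uX^u$. On the completion of $\cG$ in the form of $L_0$, the form of $X^v$ is represented by an operator $A_v$ that is unitarily equivalent to $(L_0^{(v)})^{-1}$. The spectral determinant of \cite{CGM} is
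\begin{gather*}
\Xi=\det\Big(1+\sum_{v\in\cA^\circ}c_vA_v\Big).
\end{gather*}
For positive coefficients it satisfies
\begin{gather}
\partial\log\Xi/\partial c_v=\Tr\big(L^{(v)}\big)^{-1}.\label{dXi}
\end{gather}
By the Neumann series, this trace is real analytic in all $c_u>0$.

\subsection{Quantum periods}

Let $\bA$ be the algebra spanned by the $X^u$, $u\in\ZZ^2$, and let $\langle\cdot\rangle$ denote the coefficient of $X^0$, which is a trace on $\bA$. Put $c_u=e^{\mu_u}$. The quantum A-periods, or the quantum mirror map, are
\begin{gather}
m_v=\mu_v+\Big\langle\log\Big(1+\sum_{u\ne v}\frac{c_u}{c_v}X^{u-v}\Big)\Big\rangle,\qquad v\in\cA.\label{mirror}
\end{gather}
This series has real coefficients. Its monomials $c^\beta$ have $\beta\in\Lambda$ with a single negative entry, so that $\beta\cdot h>0$ on $\cK$. It converges and is uniformly small for $-\operatorname{Re}\mu\in h_1+\cK$ if $h_1$ is a large multiple of a point of $\cK$. Indeed, adding an affine function to $\mu$ then makes $\sum_{u\neq v}|c_u/c_v|$ small. For a boundary point $v$, only boundary coefficients occur.

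The B-periods are defined from local normal forms. A \emph{cell} $\sigma\subset\Delta$ is a lattice triangle of area $1/2$ or a lattice parallelogram of area $1$. Put $L_\sigma=\sum_{u\in\sigma}e^{m_u}X^u$.

\begin{Lemma}\label{normal}
There are formal series $U,V=1+\cdots$ in the variables $c_u$, $u\notin\sigma$, with coefficients in $\bA[c_u^{\pm1},\,u\in\sigma]$, such that $LU=VL_\sigma$.
\end{Lemma}

\begin{proof}
Let $L'=\sum_{u\in\sigma}c_uX^u$. We claim that $\bA$ is spanned by $\bA L'+L'\bA$ and the $X^u$, $u\in\sigma$. Given $w\notin\sigma$, choose an edge $[u,u']$ whose line separates $w$ from the interior of $\sigma$ and does not contain $w$. The pairs of coefficients of $X^w$ and $X^{w+u'-u}$ in $X^{w-u}L'$ and in $L'X^{w-u}$ are not proportional, because $q$ is not a root of unity. Hence $X^w$ is congruent to a combination of the $X^{w+u''-u}$, where $u''$ runs over the vertices off this edge. For a triangle, take as $u$ an endpoint at which the barycentric coordinate of $w$ is positive. The sum of the absolute values of these coordinates then decreases. For a parallelogram, which we may take to be $[0,1]^2$, take the endpoint nearer to $w$. The $\ell^1$ distance to $\sigma$ then decreases. This proves the claim.

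Order by order we obtain $LU=V\sum_{u\in\sigma}\hat c_uX^u$. Expand both sides in the cone of $\sigma$ at a vertex $v$. Since $\langle\log(\cdot)\rangle$ is additive on products, $m_v-\log\hat c_v=\langle\log V\rangle-\langle\log U\rangle$. This does not depend on $v$ and can be absorbed in $V$.
\end{proof}

Let $e=[u,u']$ be an edge of $\sigma$ and $u+w$ another vertex. The module
\begin{gather*}
H_e=\bA/\bA\big(e^{m_u}X^u+e^{m_{u'}}X^{u'}\big)
\end{gather*}
has the basis $[X^{kw}]$, $k\in\ZZ$, on which $X^{u'-u}$ acts with distinct eigenvalues. Hence the Laurent series solutions of $L_\sigma\varphi=0$ are the multiples of one series $\varphi_{\sigma,e}=[1]+\sum_{k>0}\varphi_k[X^{kw}]$. Define
\begin{gather*}
n_{\sigma,e}=\text{the coefficient of $[1]$ in }U\varphi_{\sigma,e}.
\end{gather*}

For a triangle, the ratios of the three $n_{\sigma,e}$ do not depend on $U$. To see this, bring $L_\sigma$ to the form $1+X+Y$. The module $\bA/\bA L_\sigma$ is spanned by the $X^j$, $j\in\ZZ$, and the $Y^{-k}$, $k\ge1$. If $\varphi(X)$ is the series solution, the map $a\mapsto a\varphi/\varphi$ identifies this module with
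\begin{gather}
\mathbb C[X^{\pm1}]\oplus\{\text{sums of simple fractions on one half of a $q$-progression}\}.\label{pants}
\end{gather}
So the module embeds in Laurent series, and the kernel of $L_\sigma$ on it is spanned by $[1]$. By induction on the order, $[U]$ is the only solution of $L[U]=0$ up to a scalar.

Let $e,e'$ be the edges of $\sigma$ at a vertex $v$, so that one passes from $e$ to $e'$ through $\sigma$ counterclockwise. The quantum B-periods are
\begin{gather}
B_v=\sum_{\sigma\in\cT,\ \sigma\ni v}b_{\sigma,v},\qquad b_{\sigma,v}=-i\log\frac{n_{\sigma,e}}{n_{\sigma,e'}},\qquad v\in\cA^\circ.\label{B}
\end{gather}
The series $U\varphi_{\sigma,e}$ from the two sides of an edge solve $L\varphi=0$ and are proportional. Thus $e^{iB_v}$ is the monodromy of the formal wave function around the face $v$ of the web, with its Gaussian factor removed.

Each $b_{\sigma,v}$ is a series in the $c^\beta$ with $\beta\in\Lambda$ and $\beta_u\ge0$ off $\sigma$. Inverting (\ref{mirror}), we regard $B_v$ as a power series in $Q$. Its coefficients are rational in $q^{1/2}$.

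\begin{Remark}\label{restrict}
Suppose that $\Delta\subset\Delta'$, $\cT\subset\cT'$ and $v\in\cA^\circ$. Then $B_v$ is the part of $B'_v$ with $\beta$ supported in $\cA$. To see this, grade the monomials by $\beta\cdot h$, where $h$ is the distance from $\Delta$. All series involved have terms of non-negative degree, and the part of degree zero of $B'_v$ is obtained by setting $c_u=0$ off $\Delta$.
\end{Remark}

\subsection{Grand potential}

Let $F^{\rm GV}$ be the logarithm of the topological vertex partition function of $\cT$ with string coupling $\thb$. It is the all-genus Gromov--Witten potential without constant maps \cite{AKMV,LLLZ,MOOP}. A rigid $(-1,-1)$-curve contributes $\sum_{d\ge1}\tilde Q^{d\beta}/(4d\sin^2(d\thb/2))$. We evaluate $F^{\rm GV}$ at
\begin{gather*}
\tilde Q^\beta=(-1)^{\sum_u\beta_uu_1u_2}\,e^{-\tilde t_\beta}.
\end{gather*}
The sign is the B-field of \cite{GHM}.

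Let $d_v$ be the number of edges of $\cT$ at $v$. Let $S_v$ be the area of the face
\begin{gather*}
\{p\in\RR^2:\ m_v+v\cdot p\ge m_u+u\cdot p\ \text{for all }u\},
\end{gather*}
a quadratic polynomial in $m$ when $-m$ is in the chamber. One has $\partial_uS_v=-t_e$ for an edge $e=[u,v]$, and $\partial_vS_v=\sum_{e\ni v}t_e$. Hence there is a cubic polynomial $J^{\rm pol}$ with
\begin{gather}
\partial_vJ^{\rm pol}=\frac1{2\pi\hb}\Big(S_v+\frac{\pi^2}3(6-d_v)-\frac{\hb^2}{24}d_v\Big),\qquad v\in\cA^\circ.\label{Jpol}
\end{gather}
Given a power series $F^{\rm NS}$ with $\partial_vF^{\rm NS}=B_v$, the grand potential is
\begin{gather*}
J=J^{\rm pol}+\frac1{2\pi}(\cE-1)F^{\rm NS}+F^{\rm GV},\qquad
\cE=\hb\frac{\partial}{\partial\hb}+\sum_{u\in\cA}m_u\partial_u,
\end{gather*}
where $\cE$ acts termwise. Terms that depend only on the boundary variables can be absorbed in $A$, and we disregard them from now on. For local $\mathbb P^2$ with boundary coefficients $1$, (\ref{Jpol}) gives $J^{\rm pol}=\frac{3m^3}{4\pi\hb}+\big(\frac{\pi}{2\hb}-\frac{\hb}{16\pi}\big)m$, as in \cite{GHM}.

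\begin{Theorem}\label{main}
Let $\cT$ be any regular unimodular triangulation of $\Delta$, and let $\hb$ satisfy \eqref{dioph}. There is a power series $F^{\rm NS}$ with $\partial_vF^{\rm NS}=B_v$ for all $v\in\cA^\circ$, and there is a number $R$ with the following property. If $\mu_u$ is real for all boundary points $u$ and $\operatorname{Re}(-\beta_e\cdot\mu)>R$ for all interior edges $e$, then the series defining $m$ and $J$ converge absolutely, and
\begin{gather*}
\Xi=e^{A}\sum_{k\in\ZZ^{\cA^\circ}}e^{J(m+2\pi ik)},
\end{gather*}
where $A$ depends only on $\hb$ and the boundary coefficients.
\end{Theorem}

In particular, in this region $L$ has a null vector exactly where the sum vanishes.

Let us record why the sum converges. For real $m=-h$ and real $\e t a$ supported in $\cA^\circ$,
\begin{gather}
\operatorname{Re}J^{\rm pol}(m+i\eta)=J^{\rm pol}(m)-\frac{E_h(\eta)}{4\pi\hb},\qquad
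E_h(\eta)=\sum_{e=[u,u']}(\beta_e\cdot h)(\eta_u-\eta_{u'})^2.\label{gauss}
\end{gather}
Once the other parts of $J$ converge, they are $o(1)(1+|\eta|)$ as $R\to\infty$. So the sum converges like a theta series, and for real $m$ the term $k=0$ dominates.

\section{Glued strip geometry}\label{s3}

\subsection{Generalities}

In Sections \ref{s3}--\ref{s5} we take $\Delta=[-n,n]^2$ and cut each unit square along the direction $(1,-1)$. The web consists of $2n$ strips glued along their vertical legs. All edges give $(-1,-1)$-curves, and $d_v=6$. We start from $m$ and construct the $c_u$. We fix a generic $h$ in the chamber and let $\operatorname{Re}m$ vary in a small ball around a large multiple of $-h$.

We use the hyperbolic gamma function $G(z)=G(\hb,2\pi;z)$ of Ruijsenaars \cite{Ru}, a form of the modular quantum dilogarithm. It is meromorphic, $G(-z)=1/G(z)$, and its zeros are $i\hb(k+\frac12)+2\pi i(k'+\frac12)$, $k,k'\ge0$. Moreover,
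\begin{gather}
\frac{G(z+i\hb/2)}{G(z-i\hb/2)}=2\cosh\frac z2,\qquad \frac{G(z+i\pi)}{G(z-i\pi)}=2\cosh\frac{\tilde z}2,\notag\\
\log G(z)=-i\Big(\frac{z^2}{4\hb}+\chi\Big)+i\sum_{d\ge1}\frac{(-1)^{d-1}e^{-dz}}{2d\sin(d\hb/2)}+i\sum_{d\ge1}\frac{(-1)^{d-1}e^{-d\tilde z}}{2d\sin(d\thb/2)}\label{G}
\end{gather}
for $\operatorname{Re}z>0$, where $\chi=(\hb+\thb)/48$. We call the three resulting factors of $G$, and their counterparts for $\operatorname{Re}z<0$, the Gaussian part, the $q$-part and the $\tilde q$-part.

For $|l|\le n$ and $-n<j\le n$ put
\begin{gather*}
a_{l,j}=m_{(j-1,l)}-m_{(j,l)},\qquad \xi_l=\tfrac12\big(m_{(n,l)}+m_{(-n,l)}\big),\\
P_l(x)=e^{\xi_l}\prod_j2\cosh\frac{x-a_{l,j}}2,\qquad g_l(x)=e^{-i\xi_lx/\hb}\prod_jG(x-a_{l,j}).
\end{gather*}
The $a_{l,j}$ are the positions of the vertical legs. Their real parts are far apart and interlace as $a_{l-1,j}<a_{l,j}<a_{l-1,j+1}$. Between $a_{l,j}$ and $a_{l,j+1}$ the leading term of $P_l$ is $e^{m_{(j,l)}+jx}$. One has $g_l(x+i\hb/2)=P_l(x)g_l(x-i\hb/2)$. The wave function of the $r$-th strip, $-n<r\le n$, is
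\begin{gather*}
\Phi_r(x)=\frac{g_r(x+i\hb(r-1)/2)}{g_{r-1}(x+i\hb r/2)}.
\end{gather*}
It solves the first order equation
\begin{gather}
P_r\big(x-\tfrac{i\hb r}2\big)\Phi_r(x-i\hb r)=P_{r-1}\big(x-\tfrac{i\hb(r-1)}2\big)\Phi_r(x-i\hb(r-1)).\label{strip}
\end{gather}
For real $m$, $|\Phi_r(x)|\asymp e^{-n|x|/2}$ at both ends of any horizontal strip.

The \emph{tower} $(l,j)$ consists of the points
\begin{gather*}
p=p(k,\nu)=a_{l,j}-i\hb l/2+i\hb k+2\pi i\nu,\qquad k\in\ZZ,\quad \nu\in\ZZ+\tfrac12 .
\end{gather*}
We call $l$ its level, and we call the tower inner if $|l|<n$ and outer otherwise. With Iverson brackets,
\begin{gather}
\operatorname{ord}_p\Phi_l=[k\ge1]-[\nu<0],\qquad \operatorname{ord}_p\Phi_{l+1}=[k\le-1]-[\nu>0].\label{ord}
\end{gather}

\subsection{Functions with dense poles}

A tower is dense in a vertical line. We handle this with series of Wolff--Denjoy type. Put $\|p\|=1+|k|+|\nu|$. A function that is holomorphic off the lines of the towers is called \emph{quasi-meromorphic} if on every bounded rectangle it has the form
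\begin{gather*}
\text{holomorphic}+\sum_p\sum_{d=1}^{d_0}\frac{c_{p,d}}{(x-p)^d},\qquad c_{p,d}=O\big(\|p\|^{-N}\big)\ \text{for every }N.
\end{gather*}

\begin{Lemma}\label{quasi}
These functions form an algebra closed under differentiation. Each has a formal Laurent series at every $p$, compatible with products and derivatives, whose coefficients grow at most polynomially in $\|p\|$ on bounded sets. A function with no polar parts on a tower extends holomorphically across its line. For real $m$, the residue theorem holds on rectangles with horizontal sides in $\operatorname{Im}x\in\frac\hb2\ZZ$.
\end{Lemma}

\begin{proof}
By (\ref{dioph}), $|p-p'|^{-1}$ is polynomially bounded in $\|p\|,\|p'\|$. Partial fractions therefore turn a product of two such series into a series of the same kind. For a product with a holomorphic function, subtract its Taylor polynomial at each $p$.

The same bound allows termwise expansion at $p$. If $x-p$ is real, then $|x-p'|\ge|p-p'|$ for all $p'$ on the tower. So this expansion is asymptotic as $x\to p$ horizontally, hence unique and multiplicative. If all polar parts vanish, only the holomorphic term remains. Finally, the reciprocal distance from $p$ to the indicated lines is polynomially bounded, so we may integrate termwise.
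\end{proof}

All our estimates are locally uniform in complex $m$, so that derivatives in $m$ may be taken termwise as well. The word ``regular'' will mean ``without polar part''.

\subsection{Wave functions and the $q$-difference equation}

We look for a row vector $\Psi=(\Psi_r)$ of the form
\begin{gather*}
\Psi_r=f_r\Phi_r,\qquad f_r(x)=1+\sum_p\frac{y_p}{e^{x-p}-1}.
\end{gather*}
The sum is over the points $p(k,\frac12)$ of the inner towers of level $r$ with $k\ge1$, and of level $r-1$ with $k\le-1$. By (\ref{ord}), on an inner tower of level $l$ only $\Psi_{l+1}$ has poles for $\nu>0$, and only $\Psi_l$ for $\nu<0$. Accordingly we put
\begin{gather*}
(r(p),r'(p))=(l+1,l)\quad(\nu>0),\qquad (r(p),r'(p))=(l,l+1)\quad(\nu<0).
\end{gather*}
The matching condition is
\begin{gather}
\Res_{x=p}\Psi_{r(p)}=\lambda_p\,\Psi_{r'(p)}(p),\qquad \text{$\lambda_p=\lambda_{l,j,\nu}$ independent of $k$}.\label{match}
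\end{gather}
In terms of the matrix units $E_{r'r}$, this means that at all points of $p+i\hb\ZZ$, with the local coordinate $\zeta$,
\begin{gather}
\Psi=HN,\qquad H\text{ regular},\qquad N=1+\lambda_pE_{r'r}/\zeta.\label{HN}
\end{gather}

The relevant ratio is
\begin{gather*}
\rho_l(x)=\frac{\Phi_{l+1}}{\Phi_l}\Big(x-\frac{i\hb l}2\Big)=\frac{g_{l+1}(x)g_{l-1}(x)}{g_l(x+i\hb/2)g_l(x-i\hb/2)}.
\end{gather*}
With $z_l=e^{\xi_{l+1}+\xi_{l-1}-2\xi_l}$ and $\sh x=2\sinh(x/2)$, it satisfies
\begin{gather}
\frac{\rho_l(x+i\hb)}{\rho_l(x)}=\frac{P_{l+1}(x+i\hb/2)P_{l-1}(x+i\hb/2)}{P_l(x)P_l(x+i\hb)},\label{rho1}\\
\frac{\rho_l(x+i\pi)}{\rho_l(x-i\pi)}=z_l^{2\pi/\hb}\prod_j\frac{4\cosh\frac12(\tilde x-\tilde a_{l+1,j})\cosh\frac12(\tilde x-\tilde a_{l-1,j})}{\sh^2(\tilde x-\tilde a_{l,j})}.\label{rho2}
\end{gather}
Since (\ref{rho2}) is $i\hb$-periodic, it suffices to impose (\ref{match}) for $\nu=\frac12$. Let $\rho^{(k)}$ be the leading Laurent coefficient of $\rho_l$ at $a_{l,j}+i\pi+i\hb k$, and write $\lambda_{l,j}:=\lambda_{l,j,1/2}=s\rho^{(0)}$. With $p_k=p(k,\frac12)$, the condition on the tower $(l,j)$ becomes
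\begin{gather}
\begin{aligned}
y_{p_k}&=w_kf_{l+1}(p_k),& w_k&=s^{-1}\rho^{(k)}/\rho^{(0)}&&(k\ge1),\\
y_{p_k}&=w_kf_l(p_k),& w_k&=s\rho^{(0)}/\rho^{(k)}&&(k\le-1),
\end{aligned}\qquad s=\frac{f_{l+1}(p_0)}{f_l(p_0)}.\label{system}
\end{gather}

\begin{Lemma}\label{solve}
The system \eqref{system} has a unique solution with every $s$ near $1$ and $y_p$ exponentially decreasing in $|k|$. The $y_p$, the $s$ and the termwise derivatives $\partial_\hb s$ are convergent power series. At fixed $a_{l,j}$ the solution is holomorphic in $z=(z_l)$ on a polydisc, and each Taylor coefficient of $f_r$ is rational in $e^x$ and meromorphic in $\hb$.
\end{Lemma}

\begin{proof}
Let $e$ be the edge $[(j-1,l),(j,l)]$. By (\ref{rho1}), $w_k$ is $s^{\mp1}e^{-|k|t_e}$ times a power series in the exponentiated distances of the towers, and
\begin{gather*}
|w_k|\le\frac{|Ce^{-t_e}|^{|k|}}{|(q;q)_{|k|}\,(q;q)_{|k|-1}|}.
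\end{gather*}
The series $\sum x^k/(q;q)_k=\exp\sum x^d/(d(1-q^d))$ converges for $|x|<1$ by (\ref{dioph}). Hence $|w_k|\le\epsilon^{|k|}$ with $\epsilon$ as small as we like. The entries $1/(e^{p-p'}-1)$ in (\ref{system}) always have $p\ne p'$ and grow polynomially. So the linear equations are solved by a Neumann series, and the last equation is a contraction $s=1+O(\epsilon)$.

These estimates are uniform when the $e^{-t_e}$ vary independently in a polydisc. Applying $\partial_\hb$ to the system costs only polynomial factors, so the resulting linear system has a convergent solution too. The last assertion follows from $w_k=O(z_l^{|k|})$.
\end{proof}

We write $L^\flat$ for the image of $L$ under the automorphism $X^{(j,l)}\mapsto(-1)^lX^{(j,l)}$.

\begin{Theorem}\label{curve}
There is an operator $L$ of the form \eqref{L} such that $L^\flat\Psi=0$. Its rows $T_l(x)=\sum_jc_{(j,l)}e^{jx}$ satisfy $T_{\pm n}=P_{\pm n}$.
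\end{Theorem}

\begin{proof}
Let $W_l(x)$ be the determinant with the rows $\Psi(x-i\hb l')$, $|l'|\le n$, $l'\neq l$. Then $\sum_l(-1)^lW_l(x)\Psi(x-i\hb l)=0$. Put
\begin{gather*}
W(x)=\frac{g_n(x-i\hb(n+1)/2)}{g_{-n}(x+i\hb(n+1)/2)}.
\end{gather*}
By (\ref{strip}), the diagonal term of $W_l$ with all $f_r=1$ equals $W(x)P_l(x-i\hb l/2)$. The ratios $\Phi_r(x-i\hb)/\Phi_r(x)$ are $2\pi i$-periodic and tend to non-zero constants at both ends. Thus $W_l/W$ is $2\pi i$-periodic and $O(e^{n|\operatorname{Re}x|})$.

It is regular on the inner towers by (\ref{HN}), since $\det N=1$. On the towers of level $n$, the entries of the last column divided by $g_n(x-i\hb(n+1)/2)$ are regular, and those with $l'<n$ are divisible by $P_n(x-i\hb n/2)$. The level $-n$ is symmetric. Hence $W_l/W$ is a Laurent polynomial in $e^x$ of degree at most $n$, and $W_{\pm n}/W=C_\pm P_{\pm n}(x\mp i\hb n/2)$.

As $\operatorname{Re}x\to+\infty$, the Vandermonde formula gives $C_\pm=\prod_{r<r'}(1-\gamma_r/\gamma_{r'})=:C$, where $\gamma_r=\lim\Phi_r(x-i\hb)/\Phi_r(x)$. The ratios $\gamma_r/\gamma_{r+1}$ are small, so $C\ne0$. Put $T_l(x-i\hb l/2)=W_l/(CW)$.
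\end{proof}

We shall also need the column vector $\Psi^*$ defined by
\begin{gather}
\Psi(x-i\hb l)\Psi^*(x)=0\quad(|l|<n),\qquad (-1)^nP_{\mp n}\big(x\pm\tfrac{i\hb n}2\big)\Psi(x\pm i\hb n)\Psi^*(x)=\pm1.\label{dual}
\end{gather}
The two normalizations are equivalent because $L^\flat\Psi=0$. Up to sign, the entries of $\Psi^*$ are the minors of the rows $|l|<n$ divided by $CW(x)P_n(x-i\hb n/2)P_{-n}(x+i\hb n/2)$. The foregoing proof gives the following facts.
\begin{itemize}\itemsep=0pt
\item[(a)] $\Phi_r\Psi^*_r$ is $2\pi i$-periodic. For real $m$, $\Psi$ and $\Psi^*$ are $O(e^{-n|x|/2})$ at the ends of horizontal strips.
\item[(b)] On the inner towers, $N\Psi^*$ is regular.
\item[(c)] On the towers of level $n$, all components are regular except the last ones. For these, $\Psi_n(x)/g_n(x+\frac{i\hb(n-1)}2)$ and $\Psi_n^*(x)g_n(x-\frac{i\hb(n-1)}2)$ are regular.
\item[(d)] On the towers of level $-n$, all components are regular except the first ones. For these, $\Psi_{1-n}(x)g_{-n}(x-\frac{i\hb(n-1)}2)$ and $\Psi^*_{1-n}(x)/g_{-n}(x+\frac{i\hb(n-1)}2)$ are regular.
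\end{itemize}

\subsection{Matching constants and quantum periods}

The constant $\lambda_{l,j}=s\rho^{(0)}$ contains one or two factors $G^{\pm1}$ for each other tower of level $l$ or $l\pm1$. The factor from the tower $(l,j)$ itself depends only on $\hb$. By the $q$-part of $\lambda_{l,j}$ we mean $s$ times the $q$-parts of the former factors.

\begin{Lemma}\label{periods}
The coefficients of $L$ are related to $m$ by \eqref{mirror}. For $v=(j,l)\in\cA^\circ$, the $q$-part of $\lambda_{l,j+1}/\lambda_{l,j}$ is $e^{iB_v}$.
\end{Lemma}

\begin{proof}
We grade monomials by $h$. Away from the towers, $f_r-1$ is of higher order and the diagonal term of $W_l$ dominates. Hence $c_u=e^{m_u}(1+\text{higher order})$.

Let $\sigma$ be a triangle of the $r$-th strip. Its horizontal edge corresponds to a tower. Expand by (\ref{G}) all factors $G$ of $\Phi_r$ except that of this tower, with $x$ near the tower. The $\tilde q$-parts commute with $\bA$ and can be dropped. What remains is $\Psi_r=f_\sigma\varphi_\sigma$. Here $\varphi_\sigma$ is $G^{\pm1}$ times a Gaussian, and $f_\sigma$ is $f_r$ times the $q$-parts. By (\ref{strip}), $L_\sigma^\flat\varphi_\sigma=0$.

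Each term of $f_\sigma=1+\cdots$ belongs to the space (\ref{pants}), so that $f_\sigma\varphi_\sigma=U^\flat\varphi_\sigma$ for some $U=1+\cdots$. Now $L^\flat\Psi_r=0$ means $LU=VL_\sigma$. By the last paragraph of the proof of Lemma \ref{normal}, the two sides of (\ref{mirror}) differ by the same amount at the three vertices of $\sigma$, hence at all points of $\cA$. At the corner $(n,n)$ they agree, because $T_n=P_n$.

By uniqueness we may compute $n_{\sigma,e}$ with this $U$. For a non-horizontal edge $e$, the module $H_e$ consists of the Laurent polynomials in $e^x$ times a Gaussian. So $n_{\sigma,e}$ is the constant term of $f_r$ times all $q$-parts, expanded in the corresponding gap between two towers. It is the same for both adjacent triangles and cancels in (\ref{B}).

For the horizontal edge, $H_e$ is the module of functions on $\{p_k\}$, and $[1]$ is the delta function at $p_0$. Taking values, or residues, at the $p_k$ maps $\varphi_\sigma$ to a multiple of $\varphi_{\sigma,e}$. Hence $n_{\sigma,e}=f_\sigma(p_0)$. By the last equation of (\ref{system}), the ratio of these numbers for the triangles above and below $e$ is the $q$-part of $\lambda$. Inserting this in (\ref{B}) proves the lemma.
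\end{proof}

In particular, $B_v$ and $\partial_\hb B_v$ converge. For real $m$ the $c_u$ are positive, and the boundary coefficients do not change when an interior $m_v$ varies.

Let $C_{ll'}$ be $2$ for $l=l'$, $-1$ for $|l-l'|=1$, and $0$ otherwise. Put
\begin{gather*}
F^{\rm strip}=-\sum_{\operatorname{Re}a_{l,j}<\operatorname{Re}a_{l',j'}}C_{ll'}\sum_{d\ge1}\frac{\big((-1)^{l-l'}e^{\tilde a_{l,j}-\tilde a_{l',j'}}\big)^d}{4d\sin^2(d\thb/2)}.
\end{gather*}

\begin{Lemma}\label{euler}
For $v=(j,l)\in\cA^\circ$,
\begin{gather*}
\frac1{2\pi i}\,\cE\log\frac{\lambda_{l,j+1}}{\lambda_{l,j}}=\partial_v\big(J^{\rm pol}+F^{\rm strip}\big)+\frac1{2\pi}\cE B_v .
\end{gather*}
\end{Lemma}

\begin{proof}
The $q$-part is given by Lemma \ref{periods}. Consider $\log\rho^{(0)}$ for a tower at $a$. Let another tower, of level $l'$, lie at $a-\delta$, and let $\varsigma$ be the sign of $\operatorname{Re}\delta$. The operator $\cE$ kills $\delta/\hb$, $\xi_l/\hb$ and $e^{\pm\tilde\delta}$. Up to such terms, the Gaussian part contributes
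\begin{gather*}
-i\varsigma\Big(\frac{\delta^2-\pi^2}{4\hb}+\chi\Big)\quad(l'=l\pm1),\qquad
2i\varsigma\Big(\frac{\delta^2-\pi^2}{4\hb}+\chi-\frac\hb{16}\Big)\quad(l'=l).
\end{gather*}
The terms with $\delta^2$, together with $-ia(\log z_l)/\hb$, are $i/\hb$ times a primitive of the height of the faces of level $l$ above the point $a$. Between $a_{l,j}$ and $a_{l,j+1}$ they give $iS_v/\hb$. In this interval the sum of the signs $\varsigma$ grows by $4$ for $l'=l\pm1$ and by $2$ for $l'=l$. So the constants give $-i\hb/4$. Since $\cE$ fixes $S_v/\hb-\hb/4$, we obtain (\ref{Jpol}) with $d_v=6$.

Up to terms killed by $\cE$, the $\tilde q$-part contributes
\begin{gather*}
i\varsigma\,C_{ll'}\sum_{d\ge1}\frac{\cot(d\thb/2)}{2d}\big((-1)^{l-l'}e^{-\varsigma\tilde\delta}\big)^d.
\end{gather*}
Because $\cE\thb=-\thb$, the operator $\cE/2\pi i$ turns this into the $a$-derivative of the corresponding term of $F^{\rm strip}$. Finally, $\partial_v=\partial/\partial a_{l,j+1}-\partial/\partial a_{l,j}$.
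\end{proof}

\subsection{Example: Resolved conifold}

The computation in Lemma \ref{periods} applies to the unit square as well. It has one strip, with $f=1$ and one tower at each of the levels $0$ and $1$. Let $\varsigma$ be the sign of $a_1-a_0$, so that the K\"ahler parameter is $t=\varsigma(a_1-a_0)$.

On the two vertical sides of the square $n_{\sigma,e}=1$, and the diagonal cancels. On the top and bottom sides, $n_{\sigma,e}$ is the $q$-part of $G(a_1-a_0+i\pi)^{-1}$ and of $G(a_0-a_1+i\pi)$. Both equal $\exp\big(i\varsigma\sum_de^{-dt}/(2d\sin(d\hb/2))\big)$. Hence at each of the four corners
\begin{gather}
\sum_{\sigma\ni v}b_{\sigma,v}=\partial_vF^{\rm NS}_{\rm con}(t),\qquad F^{\rm NS}_{\rm con}(t)=\sum_{d\ge1}\frac{e^{-dt}}{2d^2\sin(d\hb/2)}.\label{con}
\end{gather}
The definitions are covariant under $SL(2,\ZZ)\ltimes\ZZ^2$, so this holds for every parallelogram of area $1$.

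\section{Dual tau function}\label{s4}

\subsection{Discrete Riemann--Hilbert problem}

We now remove the poles of $\Psi$ on the inner towers. In this section $p$ runs over the points $p(0,\nu)$ of these towers. Put $D(x)=(2\pi/\hb)/(e^{\tilde x}-1)$. We seek a matrix $Y(x)=1+\sum_pY^{(p)}D(x-p)$ such that at $p$ only the row $r'(p)$ has a pole, and
\begin{gather}
\Res_{x=p}Y_{r'(p)}=-\lambda_pY_{r(p)}(p).\label{RH}
\end{gather}
Equivalently, $NY$ is regular. This is a linear system with the matrix $1-K$, and we put
\begin{gather*}
K_{pp'}=-\delta_{r(p),r'(p')}D(p-p')\lambda_{p'},\qquad \tau=\det(1-K).
\end{gather*}

By (\ref{rho2}) and the estimate used in Lemma \ref{solve}, $\lambda_p$ decreases exponentially in $|\nu|$, whatever $\operatorname{Im}m$ is. After conjugation by $|\lambda|^{1/2}$ the entries of $K$ are absolutely summable. So $\tau$ is holomorphic in $m$, and its expansion in principal minors converges absolutely.

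For real $m$, (\ref{G}) gives $|\lambda_{l,j}|\asymp e^{-\tilde t_e/2}$, hence $|\lambda_p|\le(Ce^{-\tilde t_e})^{|\nu|}$. Then $K$ is small, $\tau\neq0$, and $Y$ exists and is quasi-meromorphic. Its determinant is regular and bounded, so $\det Y=1$.

From now on a dot denotes $\partial_v$ for one interior point $v$, and a prime on a function denotes $\partial_x$.

\begin{Lemma}\label{malgrange}
Put $h_p=(Y'Y^{-1})_{r(p)r'(p)}$, which is regular at $p$. Then
\begin{gather*}
\partial_v\log\tau=\sum_p\big(\dot\lambda_ph_p(p)+\lambda_p\,\dot p\,h'_p(p)\big)=\sum_p\Res_{x=p}\tr\big(N^{-1}\dot N\,Y'Y^{-1}\big).
\end{gather*}
\end{Lemma}

\begin{proof}
As a function of $x$, the matrix $D(x-x')Y(x)Y(x')^{-1}$ satisfies (\ref{RH}), vanishes at $+\infty$, is bounded at $-\infty$, and has residue $1$ at $x'$. Hence $M(x,x')=D(x-x')(Y(x)Y(x')^{-1}-1)$ is given by
\begin{gather*}
M_{rr'}(x,x')=-\sum_{p,p'}\delta_{r,r'(p)}D(x-p)\,\lambda_p\,(1-K)^{-1}_{pp'}\,\delta_{r(p'),r'}D(p'-x').
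\end{gather*}
Insert $(1-K)^{-1}=1+K(1-K)^{-1}=1+(1-K)^{-1}K$ in $-\tr((1-K)^{-1}\dot K)$ and use $K_{pp}=0$. The coefficient of $\dot\lambda_p$ is $M_{r(p)r'(p)}(p,p)$, and that of $\dot p$ is $\lambda_p(\partial_x+\partial_{x'})M_{r(p)r'(p)}(p,p)$. Since $M(x,x)=Y'Y^{-1}$, this is the first formula. The second follows from $N^{-1}\dot N=(\dot\lambda_p/\zeta+\lambda_p\dot p/\zeta^2)E_{r'r}$.
\end{proof}

\subsection{Relation to the topological vertex}

Give $p$ the charge $\epsilon_p=\operatorname{sign}\nu$. A principal minor of $K$ on a finite set $S$ vanishes unless every $r$ occurs equally often as $r(p)$ and as $r'(p)$. This means that $S$ has charge zero on each level.

In that case, exchange the columns of positive and negative charge on each level. The minor becomes a product of Cauchy determinants, one for each strip. If $S$ has $2N_l$ points on level $l$, the exchange gives the sign $(-1)^{N_l}$, and the two mutually transposed Cauchy blocks of that level give the same sign. Cauchy's formula thus yields
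\begin{gather}
\tau=\sum_S\omega(S),\qquad
\omega(S)=\prod_{p\in S}\frac{2\pi\lambda_p}\hb\prod_{\{p,p'\}\subset S}\sh(\tilde p-\tilde p')^{C_{ll'}\epsilon_p\epsilon_{p'}},\label{gas}
\end{gather}
where $l\ge l'$ are the levels of $p,p'$.

The charges of $S$ on the towers $(l,j)$ can be written uniquely as $k_{(j-1,l)}-k_{(j,l)}$ with $k\in\ZZ^{\cA^\circ}$. Let $\tau_k$ be the corresponding part of the sum.

\begin{Theorem}\label{tau}
The series $F^{\rm GV}$ converges, and
\begin{gather*}
F^{\rm GV}=F^{\rm strip}+\log\tau_0,\qquad \frac{\tau_k(m)}{\tau(m)}=\frac{\tau_0(m+2\pi ik)}{\tau(m+2\pi ik)}.
\end{gather*}
\end{Theorem}

\begin{proof}
In $\tau_0$, the numbers $|\nu|-\frac12$ on each tower are the Frobenius coordinates of a partition $\alpha$. Put $[d]=\tilde q^{d/2}-\tilde q^{-d/2}$ and
\begin{gather*}
\kappa_\alpha(d)=\sum_{i\ge1}\tilde q^{\,d(\alpha_i-i+1/2)}=\frac1{[d]}+\sum_p\epsilon_p\tilde q^{\,d\nu},
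\end{gather*}
where the first sum is read as a rational function.

By the formula of Iqbal and Kashani-Poor \cite{IKP}, reproduced in \cite[Section 3.1]{TN}, the amplitude of a strip is a product of two kinds of factors. Each vertical leg gives a principally specialized Schur function. Each pair of vertical legs, with the partitions $\alpha,\alpha'$ and joined by a curve with the parameter $\tilde Q$, gives
\begin{gather}
\exp\Big(\mp\sum_{d\ge1}\frac{\tilde Q^d}d\,\kappa_\alpha(d)\kappa_{\alpha'}(-d)\Big),\label{pair}
\end{gather}
with the upper sign for legs on the same side. In our case $\tilde Q=(-1)^{l-l'}e^{\tilde a_{l,j}-\tilde a_{l',j'}}$. On gluing, the two Schur functions of an edge $e$ and its gluing factor $(-\tilde Q^{\beta_e})^{|\alpha|}$ combine to
\begin{gather}
e^{-|\alpha|\tilde t_e}\prod_{\square\in\alpha}[\operatorname{hook}(\square)]^{-2}.\label{edge}
\end{gather}

Compare this with (\ref{gas}). The product of the two terms $1/[\pm d]$ in (\ref{pair}) gives $F^{\rm strip}$, up to a function of the boundary variables. The product of the two sums over $p$ gives the factors of (\ref{gas}) between different towers. Their leading exponentials cancel because each tower is neutral.

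Next, $\prod\lambda_p$ over one tower is the product, over the boxes of $\alpha$, of the leading coefficients of (\ref{rho2}) at $\tilde x=\tilde a_{l,j}+i\thb\cdot\operatorname{content}(\square)$. By interlacing, the leading exponentials of the factors from the other towers multiply, together with $z_l^{2\pi/\hb}$, to the constant $e^{-\tilde t_e}$. The remaining parts of these factors give the mixed terms of (\ref{pair}), since $\sum_p\epsilon_p\tilde q^{\,d\nu}=[d]\sum_\square\tilde q^{\,d\operatorname{content}(\square)}$. The factors from the tower itself and the pairs within the tower give the hook product in (\ref{edge}), by its expression in Frobenius coordinates.

This proves the first identity. The sum $\tau_0$ is unchanged if the $\lambda_p$ on one tower are multiplied by $c^{\epsilon_p}$. We may therefore assume $|\lambda_p|\le|Ce^{-\tilde t_e}|^{|\nu|}$ for all $m$, so that $\tau_0$ is a convergent series close to $1$.

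For the second identity, replace $m$ by $m+2\pi ik$. The functions $f_r$ do not change, and the labels $\nu$ on each tower are shifted. Let $S_k$ be the set of points whose charge changes sign. It is the smallest configuration in $\tau_k$. By the functional equation of $G$, $\Phi_r$ is multiplied by a constant times
\begin{gather*}
\prod_{p'\in S_k,\ \text{level }r}\sh(\tilde x-\tilde p')^{-\epsilon_{p'}}\prod_{p'\in S_k,\ \text{level }r-1}\sh(\tilde x-\tilde p')^{\epsilon_{p'}}.
\end{gather*}
Hence the weight $2\pi\lambda_p/\hb$ is multiplied by $\prod_{p'\in S_k\setminus\{p\}}\sh(\tilde p-\tilde p')^{C_{ll'}\epsilon_p\epsilon_{p'}}$, and is then inverted if $p\in S_k$. The constants drop out by neutrality of the levels. These are exactly the weights that arise when $\omega(S)/\omega(S_k)$ is written in terms of the symmetric difference of $S$ and $S_k$. Therefore $\tau(m)=\omega(S_k)\tau(m+2\pi ik)$ and $\tau_k(m)=\omega(S_k)\tau_0(m+2\pi ik)$.
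\end{proof}

\section{Trace formula}\label{s5}

\subsection{Resolvent}

Let $m$ be real, and put $\psi=\Psi Y$ and $\psi^*=Y^{-1}\Psi^*$. Both are regular on the inner towers, so they are meromorphic in the usual sense. They still satisfy $L^\flat\psi=0$, (\ref{dual}) and the bounds in (a). By (c) and (d), their poles with $\nu>0$ lie in $\operatorname{Im}x\ge\hb n/2+\pi$, and those with $\nu<0$ in $\operatorname{Im}x\le-\hb n/2-\pi$. The poles of $\psi$ have $\nu<0$ on level $n$ and $\nu>0$ on level $-n$.

\begin{Lemma}\label{resolvent}
The inverse of $L=L^{(0)}$ has the kernel
\begin{gather*}
R(x,x')=\frac{\psi(x)\psi^*(x')}{2i\hb\sinh(\pi(x-x')/\hb)}.
\end{gather*}
\end{Lemma}

\begin{proof}
For $f\in\cG$ put $\phi(x)=\int R(x,x')f(x')\,dx'$. By (\ref{dual}) the denominator causes no pole for $|\operatorname{Im}(x-x')|<\hb n$. So $\phi$ is holomorphic and $O(e^{-(n/2+\pi/\hb)|x|})$ in $|\operatorname{Im}x|\le\hb n/2$, and it lies in the form domain.

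Let $\Gamma$ be a smooth graph over $\RR$ in this strip that has height $\pm\hb n/2$ at the towers of level $\pm n$ and is real at the ends. Moving $x'$ to $\Gamma$ continues $\phi$ to the region between $\Gamma\pm i\hb n$, with no poles other than those of $\psi$. For $x\in\Gamma$, apply the Plemelj formula to the terms $l=\pm n$ of
\begin{gather*}
L\phi(x)=\sum_lT_l(x-i\hb l/2)\,\phi(x-i\hb l).
\end{gather*}
The shifts multiply the denominator of $R$ by $(-1)^l$, so the principal values cancel by $L^\flat\psi=0$. By (\ref{dual}), each of the two delta terms is $f(x)/2$. Thus $L\phi=f$ on $\Gamma$.

For $f_1\in\cG$, the form of $L$ on the pair $(f_1,\phi)$ is the sum over $l$ of the integrals of $\overline{f_1(\bar x)}\,T_l(x-i\hb l/2)\phi(x-i\hb l)$ along $\operatorname{Im}x=\hb l/2$. Move each of these lines to $\Gamma$. In doing so, $\operatorname{Im}(x-i\hb l)$ stays $\ge-\hb n/2$ over the towers of level $n$ and $\le\hb n/2$ over those of level $-n$. No pole is met, and the form equals $\langle f_1,f\rangle$. Hence $\phi=L^{-1}f$.
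\end{proof}

For a quasi-meromorphic function that decreases at both ends, put
\begin{gather*}
I[F]=\frac1{2\pi i}\int_\RR F\,dx+\sum_{\nu>0,\ \operatorname{Im}p<0}\Res_{x=p}F-\sum_{\nu<0,\ \operatorname{Im}p>0}\Res_{x=p}F,
\end{gather*}
provided that the sums converge absolutely. This replaces an integral along a contour that separates the points with $\nu>0$ from those with $\nu<0$.

For $u=(j,l)\in\cA^\circ$, the positive operator $(L^{(u)})^{-1}=X^{u/2}L^{-1}X^{u/2}$ has the continuous kernel $e^{j(x+x')/2}R(x-i\hb l/2,x'+i\hb l/2)$. Its trace is the integral of $(-1)^l(X^u\psi')\psi^*/2\pi i$ along $\operatorname{Im}x=\hb l/2$. This line separates the two kinds of poles. Since $\dot L$ contains interior monomials only, (\ref{dXi}) gives
\begin{gather}
\partial_v\log\Xi=I\big[(\dot L^\flat\psi')\psi^*\big].\label{trace}
\end{gather}

\subsection{Evaluation of the trace}

Let $\boldsymbol\Psi(x)$ be the matrix with the rows $\Psi(x-i\hb l)$, $-n<l\le n$. Its determinant $W_{-n}$ has zeros and poles on outer towers only. Put $\theta=\boldsymbol\Psi^{-1}\dot{\boldsymbol\Psi}$.

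The matrix $\theta(x+i\hb)-\theta(x)$ is annihilated by the rows $\Psi(x-i\hb l)$ with $|l|<n$, so it is $\Psi^*$ times a row vector. That vector is found from $L^\flat\dot\Psi=-\dot L^\flat\Psi$ and (\ref{dual}):
\begin{gather}
\Psi^*\,(\dot L^\flat\Psi)=\theta(x)-\theta(x+i\hb).\label{theta}
\end{gather}
The integrand of (\ref{trace}) thereby splits as
\begin{gather}
F(x)+\Theta(x)-\Theta(x+i\hb),\qquad F=(\dot L^\flat\Psi')\Psi^*,\qquad \Theta=\tr\big(\theta\,Y'Y^{-1}\big).\label{split}
\end{gather}

Write $\boldsymbol\Psi=\mathbf F\Phi$ with $\Phi=\operatorname{diag}(\Phi_r)$. The matrices $\mathbf F^{\pm1}$ are $2\pi i$-periodic, quasi-meromorphic and bounded at both ends. So $\theta$ is bounded at the ends of horizontal strips, and $\Theta$ decreases exponentially there.

Likewise $F=F_0+\sum_rF_r\Phi_r'/\Phi_r$, where $F_0$ and the $F_r$ are periodic, quasi-meromorphic and $O(e^{-|\operatorname{Re}x|})$. All but finitely many of the points in the definition of $I$ have $k\nu<0$ and $|\nu|\le C|k|$. At these points $\Phi'_r/\Phi_r$ is regular, and its Taylor coefficients grow polynomially by the functional equations of $G$ and (\ref{dioph}). The residues of $F$ there decrease faster than any power of $|k|$. Hence $I[F]$ is defined.

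\begin{Lemma}\label{first}
$I[\Theta(x)-\Theta(x+i\hb)]=\partial_v\log\tau$.
\end{Lemma}

\begin{proof}
The integral over $\RR$ gives the sum of the residues of $\Theta$ in $0<\operatorname{Im}x<\hb$. For each tower and each $\nu$ the correction terms telescope. The left side is therefore the sum, over the towers and $\nu$, of $\lim\Res_{p(k,\nu)}\Theta$ as $k\nu\to-\infty$. On outer towers these limits vanish by (\ref{ord}).

On an inner tower $\boldsymbol\Psi=\mathbf HN$ and $Y=N^{-1}\tilde H$, with $\mathbf H$ and $\tilde H$ regular and invertible. Hence
\begin{gather*}
\Theta=\tr\big(N^{-1}\dot N\,Y'Y^{-1}\big)-\tr\big(\mathbf H^{-1}\dot{\mathbf H}\,N'N^{-1}\big)+\text{regular}.
\end{gather*}
The residue of the first term does not depend on $k$. These residues add up to $\partial_v\log\tau$ by Lemma \ref{malgrange}.

The second term has the residue $\lambda_p\theta'_{rr'}(p)$, where the entry
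\begin{gather}
\theta_{rr'}=(\mathbf H^{-1}\dot{\mathbf H})_{rr'}=(\Phi_{r'}/\Phi_r)\,(\mathbf F^{-1}\dot{\mathbf F})_{rr'}\label{entry}
\end{gather}
is regular. For $k\nu<0$, (\ref{match}) gives $\lambda_p\Phi_{r'}(p)/\Phi_r(p)=w_k$. This is exponentially small, and all other factors grow polynomially. So the residue tends to zero.
\end{proof}

\begin{Lemma}\label{second}
For $v=(j,l)$, one has $2\pi i\,I[F]=\cE\log(\lambda_{l,j+1}/\lambda_{l,j})$.
\end{Lemma}

\begin{proof}
The functions $F_0$, $F_r$ are holomorphic in $z$ on a polydisc, up to a monomial factor, and the foregoing bounds are uniform. We may therefore compute order by order in $z$. In each order all functions are meromorphic in $x$ and $\hb$, and only finitely many residues enter $I$. Our identities hold for all $\hb$ satisfying (\ref{dioph}), so in each order they can be differentiated in $\hb$.

Put $\cD=\cE+(x-i\pi)\partial_x$, which commutes with the shift by $i\hb$, and
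\begin{gather*}
F_*=(\dot L^\flat\cD\Psi)\Psi^*.
\end{gather*}
One has $\Psi_r(x+2\pi i)=M_r(x)\Psi_r(x)$. By the second functional equation of $G$, the factor $M_r$ is $i\hb$-periodic and homogeneous of degree zero in $(x+i\pi,m,\hb)$. Thus $\cD+2\pi i\partial_x$ kills $M_r$, and
\begin{gather*}
(\cD\Psi_r)(x+2\pi i)=(\cD+2\pi i\partial_x)(M_r\Psi_r)=M_r\,(\cD\Psi_r+2\pi i\Psi_r').
\end{gather*}
Since $\Psi^*_r$ has the multiplier $M_r^{-1}$, we obtain $F_*(x+2\pi i)-F_*(x)=2\pi iF(x)$. The function $F_*$ decreases exponentially at both ends, so shifting the contour gives
\begin{gather}
2\pi i\,I[F]=-\sum_{\text{towers}}\sum_{k}\Res_{x=p_k}F_*,\qquad p_k=p(k,\tfrac12).\label{resF}
\end{gather}

At these points $\cD\zeta=\zeta$, so $\cD$ does not lower the order of a Laurent series. By (c) and (d), the products $\Psi_r(x-i\hb l')\Psi_r^*(x)$ with $|l'|<n$ are regular on the outer towers. Hence those towers do not contribute.

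On an inner tower, with $\lambda=\lambda_{p_k}$, one has $(\cD N)N^{-1}=(\cE\lambda-\lambda)E_{r'r}/\zeta$. By (\ref{HN}), (b) and (\ref{theta}),
\begin{gather*}
\Res_{x=p_k}F_*=(\cE\log\lambda-1)\,\lambda\big(\theta_{rr'}(p_k)-\theta_{rr'}(p_{k+1})\big).
\end{gather*}
For $k<0$, (\ref{entry}) shows that $\lambda\theta_{rr'}(p_k)$ contains the factor $w_k$. It tends to $0$ order by order as $k\to-\infty$.

For $k>0$, (\ref{match}) gives $\mathbf F=\mathbf F_1(1+w_kE_{rr'}/\zeta)$ with $\mathbf F_1$ regular and invertible, and $\lambda\Phi_{r'}/\Phi_r=\zeta^2/w_k+\cdots$. The coefficient of $\zeta^{-2}$ in $(\mathbf F^{-1}\dot{\mathbf F})_{rr'}$ is $w_k\dot p_k-w_k^2(\mathbf F^{-1}\dot{\mathbf F})_{r'r}(p_k)$. Hence $\lambda\theta_{rr'}(p_k)$ tends to the velocity $\dot a$ of the tower as $k\to+\infty$.

Thus (\ref{resF}) equals $\sum\dot a\,(\cE\log\lambda-1)$. The only non-zero velocities are $\dot a_{l,j+1}=1$ and $\dot a_{l,j}=-1$.
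\end{proof}

These computations lead to the following conclusion.

\begin{Theorem}\label{square}
For the glued strip geometry, $F^{\rm NS}$ exists, the series in $J$ converge, and \eqref{TSST} holds for the values of $\operatorname{Re}m$ fixed in Section \ref{s3}.
\end{Theorem}

\begin{proof}
By (\ref{trace}), (\ref{split}) and Lemmas \ref{euler}, \ref{first} and \ref{second},
\begin{gather}
\partial_v\log(\Xi/\tau)=\partial_v\big(J^{\rm pol}+F^{\rm strip}\big)+\frac1{2\pi}\cE B_v.\label{key}
\end{gather}
In particular $\partial_u\cE B_v=\partial_v\cE B_u$ for $u,v\in\cA^\circ$. Write $B_v=\sum B_{v,\beta}Q^\beta$. Comparing the coefficients of $t_\beta Q^\beta$ gives $\beta_uB_{v,\beta}=\beta_vB_{u,\beta}$. Apply this relation to a larger square, in which all points of $\cA$ are interior. By Remark \ref{restrict}, it shows that $B_{v,\beta}=0$ whenever $\beta_v=0$. So the power series $F^{\rm NS}$ exists, and it converges together with $\partial_\hb F^{\rm NS}$.

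Since $\partial_v(\cE-1)=\cE\partial_v$, we can integrate (\ref{key}). With Theorem \ref{tau} this gives $\Xi\,\tau_0/\tau=e^{A+J}$ for real $m$, and by analyticity for arbitrary imaginary parts of the interior variables. The function $\Xi$ is invariant under $m\mapsto m+2\pi ik$. The second identity of Theorem \ref{tau} therefore gives $\Xi\,\tau_k/\tau=e^{A+J(m+2\pi ik)}$. Now sum over $k$.
\end{proof}

\section{General toric geometry}\label{s6}

Let $Z$ denote the sum in (\ref{TSST}), as a function of $\mu$. In view of (\ref{dXi}) and (\ref{gauss}), it remains to prove that $J$ exists and converges, and that for real $\mu$
\begin{gather}
\partial Z/\partial c_v=Z\cdot\Tr\big(L^{(v)}\big)^{-1},\qquad v\in\cA^\circ.\label{ODE}
\end{gather}

\subsection{Flops}

At a generic point of a wall inside $\cK$, the subdivision has exactly one cell $\sigma$ that is a parallelogram. The adjacent triangulations $\cT$ and $\cT'$ use its two diagonals, whose classes are $\beta$ and $-\beta$.

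Konishi and Minabe \cite{KoM} proved that the vertex free energies of $\cT$ and $\cT'$ have the same coefficient at every class that is not a multiple of $\beta$, and that the multiples of $\pm\beta$ contribute the series of a rigid $(-1,-1)$-curve. The B-periods behave in the same way.

\begin{Lemma}\label{flop}
One has $B_v^{\cT}-\partial_vF^{\rm NS}_{\rm con}(t_\beta)=B_v^{\cT'}-\partial_vF^{\rm NS}_{\rm con}(-t_\beta)$, and this series contains no multiple of $\beta$.
\end{Lemma}

\begin{proof}
Let $\sigma=\sigma_1\cup\sigma_2$ in $\cT$. Take $LU=VL_\sigma$ and $L_\sigma U_i=V_iL_{\sigma_i}$ from Lemma \ref{normal}, and let $n^0_{\sigma_i,e}$ be the constants of the operator $L_\sigma$. By uniqueness we may compute $b_{\sigma_i,v}$ with $UU_i$.

On a side $e$ of $\sigma$ one has $U_i\varphi_{\sigma_i,e}=n^0_{\sigma_i,e}\varphi_{\sigma,e}$, so that $n_{\sigma_i,e}=n^0_{\sigma_i,e}n_{\sigma,e}$. On the diagonal, the two series $U_i\varphi_{\sigma_i,e}$ are proportional, and $U$ does not change their ratio. By (\ref{con}),
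\begin{gather*}
\sum_{\sigma_i\ni v}b_{\sigma_i,v}=b_{\sigma,v}+\partial_vF^{\rm NS}_{\rm con}(t_\beta).
\end{gather*}
Both sides of the assertion thus equal the sum of the $b_{\sigma',v}$ over the cells $\sigma'\ni v$ of the subdivision on the wall. All monomials of these series, and of (\ref{mirror}), have positive degree for $h$ on the wall.
\end{proof}

Now let $\Delta$ be the square, and let $\mathcal F$ be the finite set of the classes of walls, up to sign. By Theorem \ref{square} and Lemma \ref{flop}, $F^{\rm NS}$ exists in every chamber, and
\begin{gather}
J_\cT=J^{\rm pol}_\cT+\sum_{\beta\in\mathcal F}J_{\rm con}(\pm t_\beta)+J^{\rm rest}.\label{decomp}
\end{gather}
The signs make the arguments positive in the chamber. The formal series $J^{\rm rest}$ does not depend on $\cT$, so its classes satisfy $\beta\cdot h>0$ on all of $\cK$. It converges absolutely at some point. Hence it converges, and is $O(1+|\operatorname{Im}m|)$, on the whole domain $-\operatorname{Re}m\in h_1+\cK$ for a suitable $h_1$.

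The conifold term of (\ref{decomp}) is
\begin{gather*}
J_{\rm con}(t)=\frac{\cE-1}{2\pi}F^{\rm NS}_{\rm con}(t)+\sum_{d\ge1}\frac{(-1)^de^{-d\tilde t}}{4d\sin^2(d\thb/2)}
=-\frac1{2\pi i}\int_{\epsilon-i\infty}^{\epsilon+i\infty}\frac{\pi e^{-st}\,ds}{4s\sin(s\hb/2)\sin^2\pi s},
\end{gather*}
with small $\epsilon>0$, as one sees by closing the contour to the right. The integral converges for $|\operatorname{Im}t|<2\pi+\hb/2$. The residue at $s=0$ and comparison with (\ref{G}) give
\begin{gather}
J_{\rm con}(t)-J_{\rm con}(-t)=\frac1{2\pi\hb}\Big(\frac{t^3}6+\Big(\frac{\pi^2}3+\frac{\hb^2}{24}\Big)t\Big),\label{refl}\\
e^{J_{\rm con}(t+i\pi)-J_{\rm con}(t-i\pi)}=G_+(t):=G(t)\,e^{i(t^2/4\hb+\chi)}.\notag
\end{gather}
The function $G_+$ has no poles in the closed upper half plane and no zeros in the closed lower one, and $G_+(t+i\hb/2)=(1+e^{-t})G_+(t-i\hb/2)$. It follows that $e^{J_{\rm con}}$ is entire and that
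\begin{gather}
\big|e^{J_{\rm con}(t)}\big|\le e^{C(1+|\operatorname{Im}t|^2)},\qquad \operatorname{Re}t\ge0.\label{conbound}
\end{gather}

Under the flop from $\cT$ to $\cT'$, with $t=t_\beta$, the valency $d_v$ decreases by $\partial_vt\in\{0,\pm1\}$, and the polynomial $S_v$ increases by $\frac12t^2\partial_vt$. By (\ref{Jpol}), the difference $J^{\rm pol}_{\cT'}-J^{\rm pol}_\cT$ is exactly the right side of (\ref{refl}). So the functions $e^{J_\cT}$ are restrictions of one holomorphic function on $-\operatorname{Re}m\in h_1+\cK$.

The same formula shows that $E^{\cT'}_h(\eta)-E^\cT_h(\eta)=(\beta\cdot h)(\beta\cdot\eta)^2$ for the form in (\ref{gauss}). Thus the piecewise linear function $h\mapsto E_h(\eta)$ is concave on $\cK$. It is homogeneous and non-negative, so $E_{h_1+h}\ge E_{h_1}$. Replace $h_1$ by a large multiple. Then (\ref{gauss}) dominates (\ref{conbound}), and the sum $Z$ converges locally uniformly on the whole domain, walls included.

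Both sides of (\ref{ODE}) are now real analytic on the convex set $-\mu\in2h_1+\cK$. They agree on an open subset by Theorem \ref{square}, hence everywhere. For large $R$ this set contains the region $\{-\beta_e\cdot\mu>R\}$ of every triangulation. We have obtained the following result.

\begin{Theorem}\label{allsquare}
Theorem \ref{main} holds for every regular unimodular triangulation of $[-n,n]^2$.
\end{Theorem}

\subsection{Removing vertices}

Any $\Delta$ is reached from a large square by repeatedly deleting a vertex outside $\Delta$ and taking the convex hull of the remaining lattice points. Theorem \ref{main} therefore follows from Theorem \ref{allsquare} and the next lemma.

\begin{Lemma}
Let $\Delta'$ have the lattice points $\cA\cup\{w\}$. If Theorem \ref{main} holds for all triangulations of $\Delta'$, it holds for all triangulations of $\Delta$.
\end{Lemma}

\begin{proof}
Fix $\cT$ and real $(\mu_u)_{u\in\cA}$ with all $-\beta_e\cdot\mu$ large, and let $\mu_w\to-\infty$. The induced triangulation $\cT'$ of $\Delta'$ consists of $\cT$ and the triangles that join $w$ to the chain of boundary edges visible from $w$. All its classes have $\beta_w\ge0$. The edges of the chain have $t_e\to\infty$. An interior edge at $w$ either has $t_e\to\infty$, or its class is the relation between three consecutive collinear boundary points of $\Delta$. Such a class is positive on the chamber of $\cT$. So we stay in the region where the theorem holds for $\cT'$.

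Let us take the limit in (\ref{ODE}) for $v\in\cA^\circ$. The forms of $L^{(v)}$ decrease on the common core $\cG$ to the form for $\Delta$. By the min-max principle each eigenvalue converges, and the traces converge by monotone convergence.

On the other side, the mirror map tends to that of $\Delta$ with an error $O(c_w)$. The terms of $F^{\rm NS}$ and $F^{\rm GV}$ with $\beta_w>0$ disappear. The vertex sum factorizes along the chain, and the factor beyond the chain depends only on the boundary variables of $\Delta$. By this and Remark \ref{restrict}, the surviving terms that involve $\cA^\circ$ are those of $\cT$. In particular, $F^{\rm NS}$ exists for $\cT$, and the series of $\cT$ converge. The right side of (\ref{Jpol}) is the same for $\cT$ and $\cT'$.

Divide $Z$ by the factor that is independent of the interior variables of $\Delta$. By (\ref{gauss}) its terms have a common summable bound, and the term $k$ tends to zero unless $k$ is constant along the chain. The chain ends on the boundary of $\Delta'$, so such a $k$ is supported in $\cA^\circ$. The limit is therefore the sum $Z$ for $\cT$. The convergence is locally uniform in complex $(\mu_v)_{v\in\cA^\circ}$, so the derivatives converge as well. This proves (\ref{ODE}) for $\cT$.
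\end{proof}

\end{document}
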